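\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,mathrsfs,titlesec}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\setlist[enumerate]{topsep=2pt,itemsep=0pt,label=\textup{(\arabic*)},leftmargin=2em}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\titleformat{\section}[block]{\filcenter\normalfont\large\bfseries}{\thesection.}{.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
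\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lcm}{\mathrm{lcm}}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\val}{\mathrm{val}}
\let\phi=\varphi
\let\epsilon=\varepsilon

\begin{document}

\begin{center}
\textbf{\LARGE Denominators in Fourier duality for Jacobians}
\end{center}
\begin{center}
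Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{6mm}

{\small
\begin{quote}
\textbf{Abstract.} We prove that the Fourier transform on the Chow ring of a very general complex Jacobian of dimension $g\geq 3$ has denominator at least $g^{cg}$, for a constant $c>0$, although there is no obstruction in cohomology. For a very general plane curve of degree~$d$, the primes in the denominator are exactly those up to $d-2$, and the class $\theta^{g-1}/(g-1)!$ has denominator $\lcm(1,\ldots,d-2)$. These results follow from an indivisibility theorem: the modified diagonals of a very general curve, up to an order proportional to the genus, are not divisible by any prime, even modulo torsion and algebraic equivalence. The proof is by degeneration, and the range in which it works is governed by the treewidth of the dual graph. As an application we find torsion on very general Jacobians in all Beauville degrees up to a constant times~$g$.
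\end{quote}
}

\section{Introduction}

\subsection{}
Let $X$ be an abelian variety of dimension~$g$ over an algebraically closed field, and let $\cF\colon \CH(X;\bbQ)\to \CH(X^t;\bbQ)$ be Beauville's Fourier transform \cite{BeauvFourier}, \cite{BeauvChow}. Call a rational cycle class \emph{integral} if it comes from the integral Chow group, and let $N(X)$ be the least positive integer such that $N(X)\cdot\cF$ preserves integral classes. It divides~$(2g)!$. Hasan, Hassan, Lin, Manivel, McBeath and Moonen~\cite{HHLMMM} have shown that all of Fourier duality, including the Beauville decomposition, works with coefficients in $\Lambda=\bbZ[1/(2g+1)!]$. We ask to what extent denominators of this size are necessary.

Moonen and Polishchuk~\cite{MP} asked whether perhaps $N(X)=1$ for all~$X$, and they proved this for hyperelliptic Jacobians. For a very general principally polarized abelian variety of dimension at least~$4$ the answer is negative, because Engel, de Gaay Fortman and Schreieder~\cite{EGFS} have shown that its minimal cohomology class is not algebraic; see~\cite{ES} for larger primes. This kind of obstruction says nothing about Jacobians. For these, Beckmann and de Gaay Fortman~\cite{BdGF} proved that the Fourier transform in cohomology is induced by an integral cycle. Nor is there an obstruction in \'etale Chow groups, up to $2$-torsion, by a theorem of Kahn~\cite{Kahn}.

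\subsection{}
Our first main result, Theorem~\ref{thm:denominators}, is that Jacobians nevertheless require denominators of factorial type. There is a constant $c>0$ such that the Jacobian~$J$ of a very general complex curve of genus $g\geq 3$ satisfies
\[
g^{cg}\;\leq\; N(J)\;\leq\;(2g)!\,.
\]
Every prime $p\leq cg$ divides $N(J)$, and no prime $p>(g+1)/2$ does. For a very general plane curve of degree $d\geq 4$ the answer is exact: the prime divisors of $N(J)$ are the primes $p\leq d-2$, and if $\theta$ is the class of a symmetric theta divisor then
\[
n\cdot\frac{\theta^{g-1}}{(g-1)!}\ \text{is integral}\quad\Longleftrightarrow\quad \lcm(1,\ldots,d-2)\ \text{divides}\ n\,.
\]
Taking $d=4$, we see that the question of Moonen and Polishchuk has a negative answer already for abelian threefolds, where the integral Hodge conjecture is true.

\subsection{}
The source of these denominators is a theorem about divisibility in Chow groups. For a curve~$C$ in its Jacobian, write $[C]=\sum_s C_{(s)}$ for the Beauville decomposition, and let $\Gamma^n\in\CH_1(C^n)$ be the modified diagonal, which corresponds to~$C_{(n-2)}$. Ceresa~\cite{Ceresa} proved that $C_{(1)}$ is not algebraically trivial for a very general curve of genus at least~$3$. Voisin~\cite{Voisin} proved the same for $C_{(s)}$ with $s\leq d-3$ on a very general plane curve of degree~$d$. These are statements with rational coefficients.

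To show that a homologically trivial cycle over~$\bbC$ is not divisible is a different matter, since its Abel--Jacobi invariant lies in a divisible group. The first examples are due to Bloch and Esnault~\cite{BE}, who used $p$-adic Hodge theory. Their method was developed by Schoen~\cite{SchoenModn}, and it was applied to the Ceresa cycle by Rosenschon and Srinivas~\cite{RS} and by Totaro~\cite{Totaro}. It concerns cycles of codimension~$2$, and in our setting this means $s=1$.

Our second main result, Theorem~\ref{thm:rho}, treats higher values of~$s$ and all primes at once. It implies that if $C$ is a very general plane curve of degree at least $k+2$, or a very general curve of genus at least a fixed constant times~$k$, then there is a homomorphism
\[
\CH_1(J)\to \widehat{\bbZ}[x^{\pm1}]/(x-1)^{k+1}\qquad\text{with}\qquad [n]_*[C]\mapsto n\,(x^n-1)\quad\text{for all $n\in\bbZ$.}
\]
Moreover, none of $\Gamma^2,\ldots,\Gamma^{k+1}$ is divisible by any prime, even modulo torsion and algebraic equivalence. See Corollary~\ref{cor:indivisible}. The class $\theta^{g-1}/(g-1)!$ is sent to $\log x$, and the denominators of the Fourier transform come from those of the logarithm.

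\subsection{}
In \cite{HHLMMM}, Section~8, torsion classes are constructed in the groups $\CH^i_{(1)}(X;\Lambda)$. In the last section we do this in higher Beauville degree. For a very general Jacobian, for $s$ up to a constant times~$g$, and for $s<i<g$, we show that $\CH^i_{(s)}(J;\Lambda)$ contains $(\bbQ_p/\bbZ_p)^{2g}$ for every prime $p>2g+1$. If $s\geq 2$, these classes have trivial Abel--Jacobi invariant.

\subsection{}
Let us describe the method. We degenerate $C$ to a nodal curve with dual graph~$G$, using one parameter for each node. A zero-cycle on~$J$ over the function field of~$C$ then gives, for each vertex of~$G$, a zero-cycle on the tropical Jacobian that depends on the edge lengths. When an edge shrinks, the cycles at its two ends come together. Such a configuration has a homotopy invariant, and this invariant sees $(x-1)^k$ as soon as $G$ has treewidth greater than~$k$. The difficulty is that a cycle is only defined over an unknown finite cover of the base. We deal with this by showing that the cone of edge lengths lifts, as a homology class, to every such cover.

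The use of many independent smoothing parameters to obstruct integral cycles comes from~\cite{EGFS}, and the cubical complexes of Section~\ref{sec:graphs} are relatives of the Albanese graphs of that paper. Our treatment of the base change is different; it is inspired by the use of Artin vanishing in Bhatt's work on absolute integral closures~\cite{Bhatt}. For $s=1$, dual graphs have been used to prove nonvanishing of Ceresa classes in \cite{Zharkov}, \cite{CEL} and~\cite{SS}. That treewidth bounds gonality from below is a theorem of van Dobben de Bruyn and Gijswijt~\cite{vDdBG}.

For the very general curve of genus~$g$ we do not obtain the best constant. In particular, we do not know whether all primes $p\leq (g+1)/2$ divide~$N(J)$.

\subsection{Notation and conventions.}
We write $\CH(X;R)=\CH(X)\otimes R$, and $\star$ denotes the Pontryagin product. The \emph{denominator} of a rational class is the least positive integer whose product with the class is integral. A very general fibre of a family of complex varieties is isomorphic, as a scheme, to the geometric generic fibre, and we pass freely between the two. We often use that algebraically trivial cycles over an algebraically closed field form a divisible group. For a space~$Z$, we write $C_*(Z)$ for the normalized singular chain complex.

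\section{Lifting a cone to a finite cover}

\subsection{}\label{subsec:base}
Let $S$ be a smooth irreducible complex variety of dimension $m>0$, with a point~$0$ and an \'etale map $(t_1,\ldots,t_m)\colon S\to\bbA^m$ that sends $0$ to the origin. Let $K=\bbC(S)$. For a field extension $L$ of~$K$, let $\cV_L$ be the space of valuations $w\colon L^*\to\bbR$ that are trivial on~$\bbC$ and whose restriction to~$K$ has centre~$0$. It carries the topology of pointwise convergence. Define
\[
\ell\colon \cV_L\to(0,\infty)^m\qquad\text{by}\qquad \ell(w)=\bigl(w(t_1),\ldots,w(t_m)\bigr)\,.
\]

\begin{proposition}\label{prop:lift}
Let $L/K$ be finite. There exist a locally compact polyhedron~$\Sigma$, a continuous map $\Sigma\to\cV_L$ such that $\ell\colon\Sigma\to(0,\infty)^m$ is proper, and a Borel--Moore class $[\Sigma]\in H_m^{\BM}(\Sigma,\bbZ)$ such that $\ell_*[\Sigma]$ is the fundamental class of $(0,\infty)^m$.
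\end{proposition}

\begin{proof}
We may enlarge $L$ and assume it is Galois over $\bbC(t_1,\ldots,t_m)$. Let $\bbG\subset(\bbP^1)^m$ be the open torus. Choose a smooth projective model $\bar U$ of~$L$ on which the $t_i$ define a morphism to $(\bbP^1)^m$, and such that the complement of the preimage~$U$ of~$\bbG$ is a simple normal crossings divisor $\bigcup_j D_j$ whose nonempty intersections are connected. The map $\pi\colon U\to\bbG$ is proper and generically finite.

We first show that for every $n\geq 1$ the map
\begin{equation}\label{eq:Hc}
\pi^*\colon H^m_c(\bbG,\bbZ/n)\to H^m_c(U,\bbZ/n)
\end{equation}
is injective. Let $Q={}^p\tau^{\geq0}R\pi_*(\bbZ/n)[m]$, where the truncation is for the perverse t-structure. The composition factors of the perverse sheaf $(\bbZ/n)[m]$ on~$\bbG$ are constant sheaves $\bbF_q[m]$, so each of its nonzero subobjects has full support. The map $(\bbZ/n)[m]\to{}^p\!H^0(Q)$ is injective on a dense open set, and is therefore injective. Hence the cone of $(\bbZ/n)[m]\to Q$ lies in ${}^p\!D^{\geq0}$. As $\bbG$ is affine, this cone has $H^{-1}_c=0$ by Artin's theorem (\cite{BBD}, Corollaire~4.1.2). So $H^m_c(\bbG,\bbZ/n)$ injects into $H^0_c(\bbG,Q)$, and this map factors through~\eqref{eq:Hc}.

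Let $\Sigma_0$ be the set of vectors $(\lambda_j)$ with $\lambda_j\geq0$ such that the $D_j$ with $\lambda_j>0$ have a common point. It is a finite cone complex of dimension at most~$m$, and it parametrizes a continuous family of monomial valuations of~$L$. If $\mathrm{div}(t_i)=\sum_j a_{ij}D_j$, evaluation on the~$t_i$ is the map $\ell\colon\Sigma_0\to\bbR^m$ with coordinates $\sum_j a_{ij}\lambda_j$. This map is proper, because for every~$j$ some $a_{ij}$ is nonzero, and the zeros and poles of each~$t_i$ are disjoint.

Let $s_j$ be the canonical section of $\cO(D_j)$. Choose hermitian metrics such that a collection of the sets $\{\|s_j\|<1\}$ has a common point only if the corresponding divisors do. The functions $\max\{0,-\log\|s_j\|\}$ define a proper map $\mu\colon U(\bbC)\to\Sigma_0$. The composite $\ell\circ\mu$ is at bounded distance from $\Log\circ\pi$, where $\Log=(-\log|t_i|)_i$, so these two maps are properly homotopic. Let $\kappa$ be the orientation class in $H^m_c(\bbR^m,\bbZ)$. Then $\Log^*\kappa$ generates $H^m_c(\bbG,\bbZ/n)\cong\bbZ/n$. By the injectivity of~\eqref{eq:Hc}, the image of $\ell^*\kappa$ in $H^m_c(\Sigma_0,\bbZ)/n$ has order~$n$, for all~$n$. As $H^m_c(\Sigma_0,\bbZ)$ is finitely generated, some homomorphism to~$\bbZ$ sends $\ell^*\kappa$ to~$1$. In other words, there is a class in $H_m^{\BM}(\Sigma_0,\bbZ)$ of degree~$1$ over~$\bbR^m$.

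Let $\Sigma\subset\Sigma_0$ be the preimage of $(0,\infty)^m$, and let $[\Sigma]$ be the restriction of this class. The centre of a valuation $w\in\Sigma$ on the normalization of~$\bbA^m$ in~$L$ is one of the finitely many points over the origin, and it is a locally constant function of~$w$. The Galois group permutes these points transitively and does not change~$\ell$. Applying a suitable automorphism of~$L$ on each connected component of~$\Sigma$, we obtain a map to~$\cV_L$.
\end{proof}

\section{Some results about graphs of large treewidth}\label{sec:graphs}

\subsection{}\label{subsec:haven}
Our graphs are finite and have no loops. If $B$ is a set of vertices of a graph~$G$, we write $G-B$ for the graph obtained by deleting $B$ and the edges that meet~$B$. The only property of treewidth that we need is the following consequence of a theorem of Seymour and Thomas~\cite{ST}. If $G$ has treewidth greater than~$k$, one can choose for every set~$B$ of at most $k+1$ vertices a connected component $\beta(B)$ of $G-B$, in such a way that
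\begin{equation}\label{eq:haven}
B\subset B'\quad\Longrightarrow\quad\beta(B')\subset\beta(B)\,.
\end{equation}
For the complete graph on at least $k+2$ vertices, for instance, one takes $\beta(B)=G-B$.

Let $b(k)$ be the least first Betti number of a connected graph of treewidth greater than~$k$. Complete graphs show that $b(k)\leq k(k+1)/2$. The treewidth of a trivalent expander is proportional to its number of vertices (\cite{GM}, Proposition~1), so there is a constant $c_0$ with
\begin{equation}\label{eq:linear}
b(k)\leq c_0\,k\qquad\text{for all $k\geq1$.}
\end{equation}

\subsection{}\label{subsec:YH}
Fix $k\geq1$ and connected graphs $G_1,\ldots,G_r$ of treewidth greater than~$k$, with base vertices $o_i\in G_i$. (The case $r=1$ contains all the ideas.) Let $G$ be their disjoint union, with vertex set~$V$ and edge set~$E$, and orient the edges. Put
\[
A=\bbZ[x_1^{\pm1},\ldots,x_r^{\pm1}]\big/\bigl((x_1-1)^{k+1},\ldots,(x_r-1)^{k+1}\bigr)\,,
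\]
and write $x^n=x_1^{n_1}\cdots x_r^{n_r}$ for $n\in\bbZ^r$.

Let $\cH$ be the set of subgraphs $H\subset G$ such that every $H\cap G_i$ is nonempty and connected, ordered by inclusion. Its minimal elements are the tuples $v=(v_1,\ldots,v_r)$ with $v_i$ a vertex of~$G_i$; we call them \emph{transversals}. Two transversals are \emph{adjacent along} an edge~$e$ if one is obtained from the other by replacing one end of~$e$ by the other end. Any two transversals contained in $H\in\cH$ are connected by a chain of adjacencies along edges of~$H$.

For $H\in\cH$, with edge set $E(H)$, define
\[
Y_H=\bbR^{E\setminus E(H)}\big/H_1(G,H;\bbZ)\,.
\]
For $H\subset H'$ the coordinate projection gives a map $Y_H\to Y_{H'}$. If $H$ is a transversal then $Y_H$ equals $Y=\bbR^E/H_1(G,\bbZ)$. Let $a\colon G\to Y$ be the map that sends each~$o_i$ to~$0$ and each edge~$e$ to a unit segment in the direction of the basis vector~$e$. For $n\in\bbZ^r$ and a transversal~$v$, put $a_n(v)=\sum_i n_i\,a(v_i)$. The image of $a_n(v)$ in~$Y_H$ is the same for all $v\subset H$.

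\subsection{}\label{subsec:H0}
For a functor $F$ from~$\cH$ to chain complexes, let $\bbH^0(F)$ be the group of morphisms from the constant functor~$\bbZ$ to~$F$ in the derived category of such functors. The simplicial chain complexes of the posets $\cH_{\leq H}$ form a projective resolution of~$\bbZ$. A class in $\bbH^0(F)$ is therefore represented by a chain map that assigns to every flag $H_0<\cdots<H_q$ a $q$-chain in $F(H_q)$. The points $a_n(v)$ define a morphism $\bbZ\to C_*(Y_\bullet)$, whose class we denote by $\langle n\rangle$.

\begin{proposition}\label{prop:lambda}
There is a homomorphism $\lambda\colon\bbH^0\bigl(C_*(Y_\bullet)\bigr)\to A$ with $\lambda\langle n\rangle=x^n$ for all $n\in\bbZ^r$.
\end{proposition}

\begin{proof}
Divide $Y_H$ into unit cubes. The standard triangulation of a cube gives a quasi-isomorphism from cellular to singular chains that is compatible with coordinate projections, so we may use cellular chains. The boundary map of the pair $(G,H)$ identifies the group of vertices of~$Y_H$ with $\bbZ^{V\setminus V(H)}$. Its group ring is
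\[
R_H=R/(y_u-1\mid u\in V(H))\,,\qquad\text{where}\quad R=\bbZ[y_u^{\pm1}\mid u\in V]\,.
\]
For $I\subset E$, let $F^I(H)=R_H$ if $H$ contains no edge of~$I$, and $F^I(H)=0$ otherwise. The cellular chain complex is $\bigoplus_{|I|=q}F^I$ in degree~$q$. If $e$ is an edge from $u$ to~$u'$, the differential $F^{\{e\}}\to F^\emptyset$ is multiplication by $\delta_e=y_{u'}y_u^{-1}-1$.

We have $R=\bigoplus_{B\subset V}R^B$, where $R^B=\bigotimes_{u\in B}(y_u-1)\,\bbZ[y_u^{\pm1}]$, and $R_H$ is the sum of the $R^B$ with $B$ disjoint from~$H$. Let $\cH_{B,I}\subset\cH$ consist of the subgraphs that contain no vertex of~$B$ and no edge of~$I$. Then $F^I$ is the sum over all~$B$ of the functors that are constant with value~$R^B$ on $\cH_{B,I}$ and zero elsewhere. As $\cH_{B,I}$ is closed under passing to smaller elements, the derived limits of such a functor are the cohomology groups of the poset $\cH_{B,I}$ with coefficients in~$R^B$. Each connected component of this poset has a greatest element, so the higher derived limits vanish. It follows that
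\[
\bbH^0\bigl(C_*(Y_\bullet)\bigr)=\mathrm{Coker}\Bigl(\bigoplus_{e\in E}\varprojlim F^{\{e\}}\to\varprojlim F^\emptyset\Bigr)\,,
\]
where an element of $\varprojlim F^I$ is a collection of functions $f_B\colon\cH_{B,I}\to R^B$ that are constant on connected components.

Let $\epsilon\colon R\to A$ be the ring homomorphism that sends $y_u$ to~$x_i^{-1}$ for $u\in G_i$. Note that $\epsilon(\delta_e)=0$. Call $B$ \emph{small} if it has at most $k$ vertices in each~$G_i$; if $B$ is not small then $\epsilon(R^B)=0$. If $B$ has at most $k+1$ vertices in each~$G_i$, the choices made in~\ref{subsec:haven} for the graphs~$G_i$ give an element $\beta(B)\in\cH_{B,\emptyset}$, and \eqref{eq:haven} holds. Define $\lambda$ on $\varprojlim F^\emptyset$ by
\[
\lambda\bigl((f_B)_B\bigr)=\sum_{B\ \text{small}}\epsilon\bigl(f_B(\beta(B))\bigr)\,.
\]

We check that $\lambda$ vanishes on the image of a function $f\colon\cH_{B,\{e\}}\to R^B$ as above. Let $u,u'$ be the ends of~$e$, and put $B''=B\cup\{u,u'\}$. Since $\delta_e$ lies in the ideal $(y_u-1,y_{u'}-1)$, an element of $\delta_eR^B$ can have a nonzero component in~$R^{B'}$ only if $B\subset B'\subset B''$ and $B'$ contains $u$ or~$u'$. For such~$B'$ we have $\cH_{B',\emptyset}\subset\cH_{B,\{e\}}$, and the $B'$-component of the image of~$f$ is the function $H\mapsto(\delta_ef(H))_{B'}$. If none of these sets $B'$ is small, there is nothing to prove. Otherwise $\beta(B'')$ is defined, because $B''\setminus B'$ has at most one element. By~\eqref{eq:haven} we then have $f(\beta(B'))=f(\beta(B''))$ for every small~$B'$ of this kind. So the value of~$\lambda$ is $\epsilon\bigl(\delta_e\,f(\beta(B''))\bigr)=0$.

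Finally, if an element of $\varprojlim F^\emptyset$ comes from some $f\in R$, its image under~$\lambda$ is~$\epsilon(f)$. The class $\langle n\rangle$ comes from $\prod_iy_{o_i}^{-n_i}$, and so $\lambda\langle n\rangle=x^n$.
\end{proof}

\section{An invariant of families of tropical zero-cycles}

We keep the notation of the previous section, and we suppose that $E$ is identified with a subset of $\{1,\ldots,m\}$.

\subsection{}
Let $\square=[0,\infty]^m$, with coordinates $\ell_1,\ldots,\ell_m$. We identify it with the unit cube by $\ell_j\mapsto\ell_j/(1+\ell_j)$, and we give it the standard triangulation, whose simplices are the chains of vertices for the product order. To $H\in\cH$ we attach the vertex with $\ell_j=0$ for $j\in E(H)$ and $\ell_j=\infty$ for all other~$j$. A flag $H_0<\cdots<H_q$ then gives an oriented $q$-simplex $\tau(H_\bullet)$, on which
\begin{equation}\label{eq:onsimplex}
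\ell_e=0\quad\text{for $e\in E(H_0)$}\,,\qquad \ell_{e'}=\infty\quad\text{for $e'\notin E(H_q)$}\,.
\end{equation}

By a \emph{space over}~$\square$ we mean a compact semi-algebraic set~$Z$ with a continuous semi-algebraic map to~$\square$. We write $Z^\circ$, $\partial Z$ and~$Z_\tau$ for the preimages of the interior, the boundary and a closed simplex~$\tau$. Let $M(Z)\subset\mathrm{Hom}\bigl(C^{\mathrm{simp}}_*(\square),C_*(Z)\bigr)$ be the subcomplex of maps that send each simplex~$\tau$ into $C_*(Z_\tau)$.

\begin{lemma}\label{lem:section}
Evaluation on the fundamental chain of~$\square$ gives an isomorphism
\[
H_0\bigl(M(Z)\bigr)\xrightarrow{\,\sim\,}H_m(Z,\partial Z)=H_m^{\BM}(Z^\circ)\,.
\]
\end{lemma}

\begin{proof}
Triangulate $Z$ so that all $Z_\tau$ are subcomplexes, replace singular chains by simplicial chains, and filter by the skeleta of~$Z$. Consider a simplex of~$Z$, and let $\tau$ be the smallest simplex of~$\square$ that contains its image. Its contribution to the associated graded of $M(Z)$ is, up to a shift, the cochain complex on the simplices that contain~$\tau$. This computes the compactly supported cohomology of the open star of~$\tau$, which is zero if $\tau\subset\partial\square$ and is $\bbZ$ in degree~$m$ otherwise. Hence $M(Z)\to C_{*+m}(Z,\partial Z)$ is a quasi-isomorphism.
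\end{proof}

\subsection{}\label{subsec:systems}
A \emph{system of degree}~$d$ on a space~$Z$ over~$\square$ is a collection of continuous maps $\phi_v\colon Z\to\Sym^d(Y)$, indexed by the transversals, with the following property: for every flag $H_0<\cdots<H_q$, the map $Z_{\tau(H_\bullet)}\to\Sym^d(Y_{H_q})$ induced by~$\phi_v$ is the same for all $v\subset H_0$. To a system we attach a homomorphism
\[
I_\phi\colon H_m^{\BM}(Z^\circ)\to A\,,
\]
as follows. By Lemma~\ref{lem:section}, a class in $H_m^{\BM}(Z^\circ)$ is represented by a chain map $\sigma\in M(Z)$, unique up to homotopy. The rule
\[
(H_0<\cdots<H_q)\mapsto\phi_{v,*}\,\sigma\bigl(\tau(H_\bullet)\bigr)\in C_q\bigl(\Sym^d(Y_{H_q})\bigr)\qquad(v\subset H_0)
\]
does not depend on~$v$, and it therefore commutes with boundaries. So it defines a class in $\bbH^0\bigl(C_*(\Sym^d(Y_\bullet))\bigr)$. Next consider the natural maps of simplicial sets
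\[
\Sing\bigl(\Sym^d(Y_H)\bigr)\longleftarrow\Sym^d\bigl(\Sing(Y_H)\bigr)\longrightarrow\bbZ\bigl[\Sing(Y_H)\bigr]\,,
\]
of which the second is the sum. The first is a weak equivalence, because $\Sym^d$ commutes with geometric realization and preserves homotopy equivalences. They give a morphism $C_*(\Sym^d(Y_\bullet))\to C_*(Y_\bullet)$ in the derived category. We apply this morphism and then~$\lambda$.

The construction has two evident properties. If $f\colon Z'\to Z$ is a continuous map over~$\square$ then $I_{\phi\circ f}=I_\phi\circ f_*$. If $\phi$ and~$\phi'$ are systems on~$Z$ of degrees $d$ and~$d'$ then $I_{\phi+\phi'}=I_\phi+I_{\phi'}$, as one sees by carrying out the first step with $\Sym^d\times\Sym^{d'}$.

\subsection{}
Let $T=H_1(G,\bbR)/H_1(G,\bbZ)\subset Y$. The coordinates embed $T$ in $(\bbR/\bbZ)^E$, and two points of~$T$ have the same image in~$Y_H$ if and only if their coordinates outside $E(H)$ agree.

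For $\ell\in(0,\infty)^m$, let $P_\ell\colon\bbR^E\to H_1(G,\bbR)$ be the orthogonal projection for the quadratic form $\sum_e\ell_eu_e^2$. It induces a retraction $P_\ell\colon Y\to T$, and $P_\ell\circ a$ is the Abel--Jacobi map of the metric graph with edge lengths~$\ell_e$. By Kirchhoff's formula, $P_\ell$ is a convex combination of the projections that send each edge to its fundamental cycle for a spanning forest. Its matrix entries therefore have absolute value at most~$1$. Self-adjointness gives $\ell_{e'}P_\ell(e)_{e'}=\ell_eP_\ell(e')_e$, and hence
\begin{equation}\label{eq:Pbound}
\bigl|P_\ell(e)_{e'}\bigr|\leq\ell_e/\ell_{e'}\qquad\text{for all $e,e'\in E$.}
\end{equation}

\begin{definition}\label{def:admissible}
Let $\Sigma$ be a locally compact polyhedron with a proper map $\ell\colon\Sigma\to(0,\infty)^m$. A collection of continuous maps $\phi_v\colon\Sigma\to\Sym^d(T)$, indexed by the transversals, is an \emph{admissible family} if there is a constant~$c$ with the following property. At every point of~$\Sigma$, and for all $v$ and~$v'$ adjacent along an edge~$e$, the $d$ points of~$\phi_v$ can be matched with those of~$\phi_{v'}$ in such a way that, for all $e'\in E$, the $e'$-coordinates of matched points are at distance at most $c\cdot\ell_e/\ell_{e'}$ in~$\bbR/\bbZ$.
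\end{definition}

By~\eqref{eq:Pbound}, for every $n\in\bbZ^r$ the maps $\phi^n_v=P_\ell\bigl(a_n(v)\bigr)$ form an admissible family of degree~$1$.

\begin{proposition}\label{prop:invariant}
Let $[\Sigma]\in H_m^{\BM}(\Sigma,\bbZ)$ be a class of degree~$1$ over $(0,\infty)^m$. To every admissible family~$\phi$ on~$\Sigma$ one can attach an element $I(\phi)\in A$, such that the following hold.
\begin{enumerate}
\item\label{Iadd} $I(\phi+\phi')=I(\phi)+I(\phi')$.
\item\label{Ihom} If $\phi$ and~$\phi'$ are the two ends of an admissible family on $\Sigma\times[0,1]$ then $I(\phi)=I(\phi')$.
\item\label{Ival} $I(\phi^n)=x^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Give $T$ its piecewise linear structure. Consider the set of all $\bigl(\ell,(\phi_v)_v\bigr)$ in $(0,\infty)^m\times\prod_v\Sym^d(T)$ that satisfy the condition of Definition~\ref{def:admissible} with constant~$c$. This set is closed and semi-algebraic. Its closure $Z_{d,c}$ in $\square\times\prod_v\Sym^d(T)$ is a space over~$\square$. On approaching a point of $\tau(H_\bullet)$, the ratios $\ell_e/\ell_{e'}$ with $e\in E(H_0)$ and $e'\notin E(H_q)$ tend to zero, by~\eqref{eq:onsimplex}. So the projections $Z_{d,c}\to\Sym^d(T)$ form a system in the sense of~\ref{subsec:systems}.

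An admissible family with constant~$c$ gives a proper map $\Sigma\to Z_{d,c}^\circ$. We define $I(\phi)$ by pushing forward $[\Sigma]$ and applying the homomorphism attached to this system. By functoriality, the result does not change if we increase~$c$. Assertion~\ref{Ihom} holds because properly homotopic maps agree on Borel--Moore homology. For~\ref{Iadd}, apply the two properties noted in~\ref{subsec:systems} to the closure of the fibre product of $Z_{d,c}^\circ$ and $Z_{d',c}^\circ$ over $(0,\infty)^m$.

For~\ref{Ival}, let $Z\subset\square\times\mathrm{End}(\bbR^E)$ be the closure of the graph of $\ell\mapsto P_\ell$. It is a space over~$\square$ with $Z^\circ=(0,\infty)^m$, and $I(\phi^n)$ is the value of the system $P(a_n(v))$ on the fundamental class of~$Z^\circ$. Over $\tau(H_\bullet)$ we have $P(e)_{e'}=0$ for $e\in E(H_0)$ and $e'\notin E(H_q)$, by~\eqref{eq:Pbound}. It follows that the maps
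\[
(\ell,P,u)\mapsto\bigl((1-u)P+u\cdot\id\bigr)\bigl(a_n(v)\bigr)
\]
form a system on $Z\times[0,1]$. (The endomorphism in brackets is the identity on $H_1(G,\bbR)$, so it acts on~$Y$.) We may therefore replace our system by the constant system $a_n(v)$. A chain map $\sigma$ that represents the fundamental class sends each vertex of~$\square$ to a $0$-chain of degree~$1$, and constant maps kill normalized chains of positive degree. So the constant system gives the class~$\langle n\rangle$, and we conclude by Proposition~\ref{prop:lambda}.
\end{proof}

\section{Application to zero-cycles on Jacobians}

\subsection{}\label{subsec:setup}
Let $S$ and~$K$ be as in~\ref{subsec:base}. For $i=1,\ldots,r$, let $\cC_i\to S$ be a flat projective family of connected nodal curves of genus~$g_i$, with smooth generic fibre~$C_i$ and with a section~$o_i$ in the smooth locus. Let $G_i$ be the dual graph of the fibre over~$0$; its base vertex is the component that meets~$o_i$. We make two assumptions:
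\begin{enumerate}[label=\textup{(\Alph*)}]
\item each $G_i$ has no loops and has treewidth greater than~$k$;
\item the nodes are smoothed independently, that is, $E$ is a subset of $\{1,\ldots,m\}$, and at the node~$e$ the family is given, \'etale locally, by an equation $yy'=t_e$.
\end{enumerate}
Let $J_i$ be the Jacobian of~$C_i$, embed $C_i$ in~$J_i$ by means of~$o_i$, and put $X=J_1\times\cdots\times J_r$. For an extension $L$ of~$K$, let $F_L$ be the function field of $(C_1\times\cdots\times C_r)_L$, and let $F=F_{\bar K}$. The generic points of the curves give points $\eta_i\in J_i(F_K)$. For $n\in\bbZ^r$ we write $n\eta=(n_1\eta_1,\ldots,n_r\eta_r)$. Let $\widehat A=A\otimes\widehat\bbZ$.

\begin{theorem}\label{thm:rho}
There is a homomorphism $\rho\colon\CH_0(X_F)\to\widehat A$ with $\rho\bigl([n\eta]\bigr)=x^n$ for all $n\in\bbZ^r$.
\end{theorem}

For the proof we show that the tropicalization of a zero-cycle is an admissible family.

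\subsection{}\label{subsec:trop}
For a $K$-variety~$W$, let $W^\val$ be the space of pairs consisting of a point of~$W$ and a real valuation of its residue field that restricts to an element of~$\cV_K$. It is a subspace of the Berkovich space of a model of~$W$ over the trivially valued field~$\bbC$. A proper surjection of $K$-varieties induces a proper surjection of these spaces (\cite{Berkovich}, Sections 3.4 and~3.5).

The centre of a point $w\in C_i^\val$ on~$\cC_i$ lies in the fibre over~$0$. If it is the node~$e$, we send $w$ to the point that divides the edge~$e$ in the ratio $w(y):w(y')$. Otherwise we send $w$ to the vertex of the component that contains the centre. This gives a map $C_i^\val\to G_i$. It comes from the tropicalization map of a normal crossings divisor, and it is continuous; see \cite{Thuillier} and \cite{ACP}, Section~6. Over a complete algebraically closed valued field $\Omega\supset K$, with valuation in~$\cV_\Omega$, it is the retraction of the analytic curve onto its skeleton, which is $G_i$ with edge lengths~$\ell_e$.

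By the slope formula (\cite{BPR}, Section~5), this retraction sends principal divisors to principal divisors on the metric graph. Composing with $P_\ell\circ a$ we therefore get a homomorphism $X(\Omega)\to T$. These homomorphisms define maps
\[
\trop\colon\Sym^d(X)^\val\to\Sym^d(T)\,.
\]
They are continuous, because their composites with the quotient maps induced by the proper surjections $(C_1^{g_1}\times\cdots\times C_r^{g_r})^d\to\Sym^d(X)$ are continuous.

\subsection{}\label{subsec:gauss}
Let $v$ be a transversal and let $w\in\cV_L$. Pull back the product of the~$\cC_i$ to the valuation ring of~$w$. The component of its special fibre that corresponds to~$v$ determines a valuation $\zeta_v(w)$ of~$F_L$ that extends~$w$. For $r=1$ it is the vertex~$v$ of the skeleton. The construction is compatible with extensions of the valued field~$L$.

The map $\zeta_v\colon\cV_L\to\cV_{F_L}$ is continuous. Indeed, choose rational functions $u_i$ on~$\cC_i$ that are regular at the generic point of the component~$v_i$ and nonconstant on that component. Then $\zeta_v(w)$ is the only valuation of~$F_L$ that extends the Gauss valuation of $L(u_1,\ldots,u_r)$ and is nonnegative on the local rings of the~$\cC_i$ at these generic points. These are closed conditions, and $F_L$ is finite over $L(u_1,\ldots,u_r)$. So the image of~$\zeta_v$ maps properly and bijectively onto~$\cV_L$.

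An effective zero-cycle $z$ of degree~$d$ on $X_{F_L}$ is an $F_L$-point of $\Sym^d(X)$. Together with $\zeta_v(w)$ it gives a point of $\Sym^d(X)^\val$, and applying $\trop$ we obtain continuous maps
\[
\phi^z_v\colon\cV_L\to\Sym^d(T)\,.
\]
They are additive in~$z$, and for $z=[n\eta]$ we have $\phi^z=\phi^n$.

\begin{lemma}\label{lem:estimate}
For every extension $L/K$ and every effective zero-cycle $z$ on~$X_{F_L}$, there is a constant~$c$ such that the maps $\phi^z_v$ satisfy the condition of Definition~\ref{def:admissible} at all points of~$\cV_L$.
\end{lemma}

\begin{proof}
Let $v$ and~$v'$ be adjacent along an edge~$e$, say of~$G_1$. Let $L'$ be the function field of $(C_2\times\cdots\times C_r)_L$, so that $F_L=L'(C_1)$. Over a finite extension of~$F_L$, the point $z$ lifts to $(C_1^{g_1}\times\cdots\times C_r^{g_r})^d$. So there is a smooth projective curve $D$ over an algebraic closure of~$L'$, with a finite morphism $f\colon D\to C_1$, such that each of the $d$ points of~$z$ is a sum of $g_1+\cdots+g_r$ morphisms $Q\colon D\to C_i$. Let $c'$ be a bound for the degrees of these morphisms. These data do not involve a valuation.

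Now let $w\in\cV_L$. The valuations $\zeta_v(w)$ and $\zeta_{v'}(w)$ agree on~$L'$. Over a completed algebraic closure of~$L'$, they are the two ends of the edge~$e$ in the skeleton of~$C_1$. A finite morphism of curves induces a finite harmonic morphism between suitable skeleta, whose slopes are positive integers bounded by the degree (\cite{ABBR}, Section~4). Hence $e$ lifts along~$f$ to a path of length at most~$\ell_e$ in the analytic curve~$D$. Each $Q$, followed by the retraction, maps this path to a path of length at most $c'\ell_e$ in~$G_i$. By~\eqref{eq:Pbound}, the $e'$-coordinate of $P_\ell\circ a$ has slope at most $1/\ell_{e'}$ on every edge of the metric graph. The values of the $d$ points of~$z$ at the two ends of the path therefore give the required matching, with $c=c'(g_1+\cdots+g_r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rho}]
Let $L\subset\bar K$ be finite over~$K$, and choose $\Sigma$ and~$[\Sigma]$ as in Proposition~\ref{prop:lift}. By Lemma~\ref{lem:estimate}, an effective zero-cycle $z$ on $X_{F_L}$ gives an admissible family $\phi^z$ on~$\Sigma$. By Proposition~\ref{prop:invariant}, the map $z\mapsto I(\phi^z)$ extends to a homomorphism $\rho_L$ from the group of zero-cycles to~$A$, with $\rho_L([n\eta])=x^n$.

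Rational equivalence is generated by the differences $\xi(0)-\xi(\infty)$ for morphisms $\xi\colon\bbP^1_{F_L}\to\Sym^d(X)$; see \cite{Fulton}, Proposition~1.6. Let $t$ be the coordinate on~$\bbP^1$. For a valuation $w$ and $u\in\bbR$, let $w_u$ be its monomial extension with $w_u(t)=u$. Letting $u=\infty$ and $u=-\infty$ correspond to the points $t=0$ and $t=\infty$, the valuations $\zeta_v(w)_u$ and the morphism~$\xi$ give continuous maps
\[
\Sigma\times[-\infty,\infty]\to\Sym^d(X)^\val\to\Sym^d(T)\,,
\]
whose ends are $\phi_v^{\xi(0)}$ and $\phi_v^{\xi(\infty)}$. For finite~$u$ we have $\zeta_v(w)_u=\zeta_v(w_u)$. We may therefore apply Lemma~\ref{lem:estimate} to the field $L(t)$ and the generic value of~$\xi$. It shows that the condition of Definition~\ref{def:admissible} holds with a single constant for all finite~$u$, and by continuity it holds for $u=\pm\infty$. By Proposition~\ref{prop:invariant}\ref{Ihom}, $\rho_L$ factors through $\CH_0(X_{F_L})$.

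Finally, $\CH_0(X_F)$ is the direct limit of the groups $\CH_0(X_{F_L})$. Choose an ultrafilter on the set of fields~$L$ that contains, for each~$L_0$, the set of all $L\supset L_0$. As $\widehat A$ is a compact group, we can define $\rho$ as the limit of the~$\rho_L$ along this ultrafilter.
\end{proof}

\subsection{}\label{subsec:rhoprime}
We now pass to cycles over~$\bar K$. Let $\cL_i\in\Pic^0(J_{i,F})$ be the line bundle whose restriction to~$C_{i,F}$ is $\cO(\eta_i-o_i)$, and use the same name for its pullback to~$X_F$. Define
\[
\rho'\colon\CH_r(X_{\bar K})\to\widehat A\qquad\text{by}\qquad\rho'(\alpha)=\rho\bigl(c_1(\cL_1)\cdots c_1(\cL_r)\cdot\alpha_F\bigr)\,.
\]
Since $[n]^*\cL_i\cong\cL_i^{\otimes n}$, the projection formula gives $c_1(\cL_i)\cdot[n]_*[C_i]=n\bigl([n\eta_i]-[0]\bigr)$. Hence
\begin{equation}\label{eq:rhonC}
\rho'\bigl([n_1]_*[C_1]\times\cdots\times[n_r]_*[C_r]\bigr)=\prod_in_i\,(x_i^{n_i}-1)\,.
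\end{equation}
With rational coefficients, $[n]_*[C_i]=\sum_{s\geq0}n^{s+2}\,C_{i,(s)}$. Comparing the two sides of~\eqref{eq:rhonC} as polynomials in the~$n_i$, we find
\begin{equation}\label{eq:rhoCs}
\rho'\bigl(C_{1,(s_1)}\times\cdots\times C_{r,(s_r)}\bigr)=\prod_i\frac{(\log x_i)^{s_i+1}}{(s_i+1)!}\qquad\text{in $\widehat A\otimes\bbQ$.}
\end{equation}

The assumptions in~\ref{subsec:setup} are satisfied, after an \'etale base change, in the following two cases. If $g_i\geq b(k)$, there is a nodal curve of genus~$g_i$ with smooth components whose dual graph has treewidth greater than~$k$, and we take for~$S$ the product of versal deformations of such curves. The $C_i$ are then independent very general curves. If $r=1$ and $d\geq k+2$, we take the family of all plane curves of degree~$d$ near a union of $d$ general lines. Its dual graph is complete, and its nodes are smoothed independently because they impose independent conditions on curves of degree~$d$.

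For a curve $C$ with base point~$o$ and a nonempty subset $I\subset\{1,\ldots,n\}$, let $\Delta_I\subset C^n$ be the curve on which the coordinates in~$I$ are equal and the others are~$o$. The modified diagonal is $\Gamma^n=\sum_I(-1)^{n-|I|}[\Delta_I]$.

\begin{corollary}\label{cor:indivisible}
Let $k\geq2$. Let $C$ be a very general complex curve of genus $g\geq b(k)$, or a very general plane curve of degree at least $k+2$. Let $J$ be its Jacobian, and let $p$ be a prime.
\begin{enumerate}
\item There is a homomorphism $\CH_1(J)\to\widehat\bbZ[x^{\pm1}]/(x-1)^{k+1}$ that sends $[n]_*[C]$ to $n(x^n-1)$ for all $n\in\bbZ$.
\item For $2\leq n\leq k+1$, the class $\Gamma^n$ is not divisible by~$p$ in $\CH_1(C^n)$, even modulo algebraic equivalence and torsion.
\item\label{unit} If $p>2g+1$ and $0\leq s<k$, there is a homomorphism $\CH_1(J;\Lambda)\to\bbZ_p$ that vanishes on algebraically trivial cycles and sends $C_{(s)}$ to a unit.
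\end{enumerate}
\end{corollary}

\begin{proof}
Every homomorphism to~$\widehat A$ kills torsion and divisible subgroups. In particular it kills algebraically trivial cycles, so the choice of the base point does not matter. The first assertion is~\eqref{eq:rhonC}. For the third, take the coefficient of $(x-1)^{s+1}$ in~\eqref{eq:rhoCs}. For the second, restrict a cycle on~$C^n$ to the generic fibre of the first projection, push forward along the sum map $C_F^{n-1}\to J_F$, and apply~$\rho$. The image of~$\Gamma^n$ is $\rho\bigl(([\eta]-[0])^{\star(n-1)}\bigr)=(x-1)^{n-1}$.
\end{proof}

\section{The denominators of the Fourier transform}

In this section $C$ is a smooth complex curve of genus $g\geq2$. We identify its Jacobian~$J$ with~$J^t$, and we put $\gamma=\theta^{g-1}/(g-1)!$. Recall from~\cite{BeauvChow} that $C_{(0)}=\gamma$, that $\cF$ exchanges $\gamma$ and~$\theta$ up to sign, and that $\cF(C_{(s)})$ has codimension $s+1$. We begin with the upper bounds.

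\begin{lemma}\label{lem:nC}
For every $n\geq1$ the class $\frac1n\,[n]_*[C]$ is integral.
\end{lemma}

\begin{proof}
Let $\cD\subset C\times\Sym^n(C)$ be the universal divisor, let $\pi$ be the projection to $\Sym^n(C)$, and let $\kappa$ be the pullback of a theta characteristic on~$C$. The canonical section of $\cO(\cD)$ gives a section of its bundle of $(n-1)$-jets along~$C$, whose zero scheme is the curve $\{(y,ny)\}$. So the small diagonal in $\Sym^n(C)$ has class
\[
\pi_*\prod_{j=0}^{n-1}(\cD+2j\kappa)=\pi_*(\cD^n)+n(n-1)\,\pi_*(\kappa\cdot\cD^{n-1})\,.
\]
By Grothendieck--Riemann--Roch,
\[
\tfrac1n\,\pi_*(\cD^n)=(n-1)!\cdot\ch_{n-1}\bigl(R\pi_*\cO(\cD)\bigr)+\pi_*(\kappa\cdot\cD^{n-1})\,,
\]
and the right-hand side is integral. The small diagonal is thus $n$ times an integral class, and its pushforward to~$J$ is $[n]_*[C]$.
\end{proof}

\begin{proposition}\label{prop:upper}
Suppose $C$ has a map of degree~$d$ to~$\bbP^1$. Then the denominator of~$\gamma$ divides $\lcm(1,\ldots,d-1)$, and all prime divisors of $N(J)$ are less than~$d$.
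\end{proposition}

\begin{proof}
By the lemma, the classes
\[
z_j=\sum_{n=1}^j(-1)^{j-n}\binom jn\frac{[n]_*[C]}{n}\qquad(j\geq1)
\]
are integral. The coefficient of $C_{(s)}$ in~$z_j$ is the coefficient of $u^{s+1}/(s+1)!$ in $(e^u-1)^j$. So $z_j$ only involves the $C_{(s)}$ with $s\geq j-1$, and the identity $u=\log\bigl(1+(e^u-1)\bigr)$ gives
\[
\gamma=\sum_{j=1}^g\frac{(-1)^{j-1}}{j}\,z_j\,.
\]
Colombo and van Geemen (\cite{CvG}, Proposition~3.6) proved that $C_{(s)}$ is algebraically trivial for $s\geq d-1$. The terms with $j\geq d$ are therefore algebraically trivial, and by divisibility they are integral. This proves the first assertion.

Let $i_1,i_2,\Delta\colon J\to J\times J$ be the two axes and the diagonal, and let $\cP$ be the Poincar\'e bundle. By \cite{BdGF}, Lemmas 3.4 and~3.5,
\[
\ch(\cP)=(-1)^g\sum_{n\geq0}\frac{(\Delta_*\gamma-i_{1,*}\gamma-i_{2,*}\gamma)^{\star n}}{n!}\,.
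\]
Integral cycles of positive dimension have divided powers for the Pontryagin product (\cite{MP}, Theorem~1.6). So the denominator of $\ch(\cP)$ divides a power of that of~$\gamma$.
\end{proof}

\begin{theorem}\label{thm:denominators}
Let $J$ be the Jacobian of a complex curve~$C$ of genus $g\geq3$.
\begin{enumerate}
\item\label{plane} If $C$ is a very general plane curve of degree~$d$, the denominator of $\theta^{g-1}/(g-1)!$ is equal to $\lcm(1,\ldots,d-2)$, and the prime divisors of $N(J)$ are exactly the primes $p\leq d-2$.
\item\label{general} If $C$ is very general, $k\geq2$, $r\geq1$ and $g\geq r\cdot b(k)$, then $\lcm(1,\ldots,k)^r$ divides the denominator of $\theta^{g-r}/(g-r)!$, and it divides~$N(J)$.
\item\label{growth} There is an absolute constant $c>0$ such that for $C$ very general we have $N(J)\geq g^{cg}$, and every prime $p\leq cg$ divides~$N(J)$. No prime $p>(g+1)/2$ divides~$N(J)$.
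\end{enumerate}
\end{theorem}

\begin{proof}
The image of $\Sym^{g-r}(C)$ in~$J$ has class $[C]^{\star(g-r)}/(g-r)!$. Its Fourier transform is $\cF([C])^{g-r}/(g-r)!$, whose component of codimension $g-r$ is $\pm\theta^{g-r}/(g-r)!$. So for every curve the denominator of $\theta^{g-r}/(g-r)!$ divides~$N(J)$.

\ref{plane} Apply \eqref{eq:rhoCs} with $r=1$ and $k=d-2$. If $n\gamma$ is integral, then
\[
n\log x=n\sum_{j=1}^{d-2}\frac{(-1)^{j-1}}{j}\,(x-1)^j
\]
lies in~$\widehat A$, so $n$ is divisible by $1,\ldots,d-2$. The converse statements follow from Proposition~\ref{prop:upper}, since $C$ has a map of degree $d-1$ to~$\bbP^1$.

\ref{general} Write $g=g_1+\cdots+g_r$ with all $g_i\geq b(k)$, and specialize $C$ to a chain of independent very general curves $C_i$ of genus~$g_i$. Then $J$ specializes to $X=J_1\times\cdots\times J_r$. Suppose $n\,\theta^{g-r}/(g-r)!$ is integral on~$J$. By specialization of cycles (\cite{Fulton}, Section~20.3), it is integral on~$X$, where
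\[
\frac{\theta^{g-r}}{(g-r)!}=\sum_{j_1+\cdots+j_r=r}\frac{\theta_1^{g_1-j_1}}{(g_1-j_1)!}\times\cdots\times\frac{\theta_r^{g_r-j_r}}{(g_r-j_r)!}\,.
\]
A term with $j_i=0$ is killed by $c_1(\cL_i)$. So only the term $C_{1,(0)}\times\cdots\times C_{r,(0)}$ contributes to~$\rho'$, and \eqref{eq:rhoCs} shows that $n\prod_i\log x_i$ lies in~$\widehat A$. The coefficient of $\prod_i(x_i-1)^j$ shows that $j^r$ divides~$n$ for every $j\leq k$.

\ref{growth} Put $y=g/c_0$, with $c_0$ as in~\eqref{eq:linear}. Taking $k=p$ in~\ref{general}, we see that $N(J)$ is divisible by $p^{\lfloor y/p\rfloor}$ for every prime~$p$. By Mertens's theorem, $\sum_p\lfloor y/p\rfloor\log p=y\log y+O(y)$. Also, $N(J)$ is even for all $g\geq3$, because $b(2)\leq3$. This gives the first assertion. The last follows from Proposition~\ref{prop:upper}, as $C$ has gonality at most $(g+3)/2$.
\end{proof}

\begin{remark}
For a very general curve of genus $3$ or~$4$ the denominator of~$\gamma$ is~$2$. In genus $5$ or~$6$ it is~$6$, because the Wagner graph has first Betti number~$5$ and treewidth~$4$. In particular, for a very general Jacobian of dimension at least~$3$, the intersection product on $\CH^{>0}(J)$ has no divided powers, even modulo torsion.
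\end{remark}

\section{An application to torsion classes}

We now work with $\Lambda=\bbZ[1/(2g+1)!]$, and we use the Beauville decomposition and the $\mathfrak{sl}_2$-action on $\CH(J;\Lambda)$ that are constructed in \cite{HHLMMM}, Theorems 5.5 and~7.3. We also need the following theorem of Schoen~\cite{SchoenProd}. Let $W$ be a smooth projective variety over an algebraically closed subfield $k_0\subset\bbC$, and let $E$ be a complex elliptic curve with $j(E)\notin k_0$. Then the exterior product $\CH(W)\otimes\CH_0(E)_{\mathrm{tors}}\to\CH(W_\bbC\times E)$ is injective.

\begin{theorem}\label{thm:torsion}
Let $k\geq2$, let $J$ be the Jacobian of a very general complex curve~$C$ of genus $g>b(k)$, and let $p>2g+1$ be a prime. For $1\leq s\leq k$ and $s<i<g$, the group $\CH^i_{(s)}(J;\Lambda)$ contains a subgroup isomorphic to $(\bbQ_p/\bbZ_p)^{2g}$.
\end{theorem}

\begin{proof}
By Roitman's theorem, $y\mapsto[y]-[0]$ is a homomorphism on the torsion points of~$J$. Its image lies in $\CH^g_{(1)}(J;\Lambda)$. So we have a homomorphism
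\[
\psi\colon J[p^\infty]\to\CH^{g-1}_{(s)}(J;\Lambda)\,,\qquad\psi(y)=C_{(s-1)}\star\bigl([y]-[0]\bigr)\,.
\]
We claim that $\psi$ is injective. View $C$ as the geometric generic pointed curve of genus~$g$. The kernel of~$\psi$ is then stable under the Galois group, which acts irreducibly on~$J[p]$. It therefore suffices to find one point $y\in J[p]$ with $\psi(y)\neq0$.

Specialize $C$ to the union of a very general curve $C'$ of genus $g-1$ and an elliptic curve~$E$ whose $j$-invariant is transcendental over a field of definition of~$C'$. Then $J$ specializes to $J'\times E$, where $J'$ is the Jacobian of~$C'$, and $[C]$ specializes to a cycle that is algebraically equivalent to $[C'\times0]+[0\times E]$. Choose $y$ so that it specializes to a point $(0,y')$ with $y'\neq0$. The product of an algebraically trivial cycle with a torsion cycle is zero, by divisibility, and $0\times E$ is invariant under translation by $(0,y')$. Hence $\psi(y)$ specializes to $C'_{(s-1)}\times\bigl([y']-[0]\bigr)$. By Corollary~\ref{cor:indivisible}\ref{unit}, the element $C'_{(s-1)}\otimes y'$ of $\CH_1(J';\Lambda)\otimes E[p^\infty]$ is nonzero. Schoen's theorem now proves the claim.

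The group $\CH^{g-1}_{(s)}(J;\Lambda)$ has weight $g-2-s$ for the action of~$\mathfrak{sl}_2$. By \cite{HHLMMM}, Theorem~7.3(2), the $j$th power of the lowering operator $\alpha\mapsto\gamma\star\alpha$ is injective on it for $0\leq j\leq g-2-s$. Taking $j=g-1-i$, we obtain an embedding of $J[p^\infty]$ in $\CH^i_{(s)}(J;\Lambda)$.
\end{proof}

For $s\geq2$ the range of~$i$ cannot be enlarged, because $\CH^g_{(s)}(J;\Lambda)$ is torsion-free by Roitman's theorem, and $\CH^s_{(s)}(J;\Lambda)$ is its Fourier transform. The classes that we have found are then in the kernel of the Abel--Jacobi map, since $[n]^*$ acts on them as $n^{2i-s}$ and on the intermediate Jacobian as~$n^{2i-1}$.

\end{document}
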